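# Learning mixtures of Binomial, Poisson and other replicated product distributions in fully polynomial time via integral equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can a mixture of $k$ product distributions on $d$ features be learned to total variation error $\varepsilon$ in time polynomial in $d$, $k$ and $1/\varepsilon$ jointly? For Bernoulli features, statistical query lower bounds say no. We prove that this barrier disappears once every feature is drawn twice. Under that single condition we learn an arbitrary mixture in fully polynomial time, with no assumption on separation, rank or weights. Since a Poisson count can be split into two independent halves, the result covers mixtures of Poisson products. It also covers Binomial features with at least two trials, multinomial and Gamma features, and Negative Binomial features with shape at least two. We further cluster such mixtures in polynomial time at a separation that is optimal up to a constant factor. The estimator averages solutions of an integral equation, which are built from the data by a recursion that squares its own error.

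**Keywords:** Clustering; data thinning; integral equations; latent class model; natural exponential family; polynomial-time density estimation.

## 1. Introduction

In a mixture of product distributions, each observation belongs to one of $k$ hidden classes and its $d$ features are independent within the class. Examples are genotypes from several populations [22], documents on several topics, and read counts from several cell types. Polynomially many observations determine such a mixture in total variation. Its efficient learnability has been studied since Kearns et al. [16], and the main difficulty is the dependence of the running time on $k$.

For Bernoulli features there is a barrier. These mixtures encode decision trees [12] and sparse parities, and statistical query algorithms need $d^{\Omega(\log k)}$ time [6]. The barrier says nothing about Binomial features with two trials, or about Poisson, multinomial or Negative Binomial features. For these families we know of no earlier algorithm that is polynomial in $k$ without separation or rank assumptions. We show that such an algorithm exists.

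### 1.1 A brief review of existing algorithms

Earlier methods fall into five classes.

| Class | References | Cost or restriction |
|---|---|---|
| Enumeration and moment matching | [12], [6] | Arbitrary binary features; time $(d/\varepsilon)^{O(k^3)}$, improved to $O_k(1)\,(d/\varepsilon)^{O(k^2)}$ |
| Recovery of the mixing distribution | [11], [13], [17], [23] | Sample size exponential in $k$, which this stronger goal requires |
| Spectral and tensor methods | [1] | Linearly independent components; cost grows as the least singular value shrinks |
| Methods for location families | [8], [9], [10], [15], [18] | Components are translates of one distribution |
| Conditional queries | [19] | Polynomial time, given an oracle that samples conditionally on any prefix |
| Integral equations | This paper | Polynomial time from ordinary observations; two draws per feature |

Polynomial dependence on $k$ has been pursued mostly for location families. For spherical Gaussians, density estimation took quasi-polynomial time in [8] and polynomial time under bounded means in [9]. The recent preprint [10] treats polynomial-time density estimation for Gaussian location mixtures. Liu and Li [18] cluster Gaussian mixtures at nearly optimal separation, and [15] handles location families with slowly decaying characteristic functions. Count distributions are not location families.

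Repeated draws have also been used before. Chaudhuri et al. [5] use two draws per feature to separate two populations. Identifiability and consistency from grouped observations are studied in [24, 25].

### 1.2 Main contributions and summary of results

One step of our method resembles the strategy of X. Chen [7], who extended that of Jin [14]. To estimate the average of a function $\psi$ over unobserved parameters, one solves an integral equation for a kernel whose expectation is $\psi$, and averages the kernel over the data. In [7], $\psi$ approximates an indicator and the target is the proportion of false null hypotheses. Here $\psi$ is a matrix whose average reveals the linear span of the components.

Our results are as follows.

- **Density estimation.** Every mixture of $k$ product distributions with at least two draws per feature is learnable in time polynomial in all parameters (Theorem 2). The features may be arbitrary on finite alphabets, or arbitrary log-concave (Corollary 1).
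- **Classical families.** One observation per feature suffices for Poisson, Gamma, Negative Binomial, Binomial and multinomial features, under the conditions of Corollary 2. For Binomial features this locates the barrier exactly: one trial is hard for statistical queries, and two or more are easy.
- **Clustering.** Such mixtures can be clustered in polynomial time at optimal separation, up to a constant factor (Theorem 3).

The Gaussian case also follows, but we do not claim it as new.

Several tools are borrowed. Recursive projection on the leading eigenspace of a positive semidefinite moment matrix appears in [18, 9]. Barycentric spanners come from [2] and were applied to sequence models in [19]. The formula behind Construction II has the shape of the tangent space projector for tensor trains [20]. The splitting of counts is data thinning [21], and the binning of log-concave laws follows [4]. The new step is to combine a lossy compression with an error-squaring identity, so that errors in total variation do not compound over the features.

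### 1.3 Notations and conventions

For a signed measure $g$, $\|g\|$ is its $L^1$ norm. Thus $d_{TV}(P,Q)=\|P-Q\|/2$ and $\|g\otimes h\|=\|g\|\,\|h\|$. We write $g(x_1,\dots,x_j)$ for the marginal of $g$ on the first $j$ coordinates, and call it a *prefix marginal*. The point mass at $y$ is $1_y$. Vector norms are $|\cdot|_p$, and $\|\cdot\|_{op}$ is the operator norm.

Time counts arithmetic operations. Linear programming and symmetric eigendecomposition are polynomial-time subroutines, and a draw from a standard univariate law is one operation.

### 1.4 Organization of paper

Section 2 states the problem and the strategy. Sections 3 and 4 give the two constructions. Section 5 assembles the estimator and derives its consequences. Section 6 explains the failure for one draw, and Section 7 is a discussion. The proofs are in the appendices.

## 2. The estimation problem and strategy

We observe independent vectors with law

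$$\mu=\sum_{i=1}^k w_i\bigotimes_{j=1}^d P_{ij}^{\otimes n_j},\qquad n_j\ge2. \tag{1}$$

The numbers $n_j$ are known, and $N=\sum_j n_j$. The weights $w_i$ and the laws $P_{ij}$ are unknown. Until Section 5.1, each $P_{ij}$ lives on a known alphabet of at most $S$ symbols.

For an interval $I\subseteq\{1,\dots,d\}$ put $P_i^I=\bigotimes_{j\in I}P_{ij}$. The first two draws of the features in $I$ form a pair $(X,Y)$ with law $\sum_i w_iP_i^I\otimes P_i^I$.

### 2.1 The strategy for span estimation

Let $K$ be a bounded vector-valued kernel and let

$$\psi(P)=\int K(x)\,dP(x).$$

Averaging $K(X)$ estimates only $\sum_i w_i\psi(P_i^I)$, where the components can cancel. With two draws, $K(x)K(y)^\top$ solves the integral equation

$$\psi(P)\psi(P)^\top=\iint K(x)K(y)^\top\,dP(x)\,dP(y).$$

Its average therefore estimates

$$M=\sum_i w_i\,\psi(P_i^I)\psi(P_i^I)^\top. \tag{2}$$

This matrix is positive semidefinite and has rank at most $k$. Its range contains $\psi(P_i^I)$ whenever $w_i>0$, however close the components are to one another.

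For this to be useful, $\psi(P_i^I)$ must nearly determine $P_i^I$. The kernels of [7] come from Fourier transforms, generating functions and Mellin transforms. Ours come from a list of distributions that is itself learned.

**Definition 1.** Let $\mathcal R=(R_1,\dots,R_D)$ be a list of probability distributions, and write $R_\alpha=\sum_l\alpha_lR_l$. The list *$(A,\xi)$-represents* $P$ if $\|P-R_\alpha\|\le\xi$ for some $\alpha\in\mathbb R^D$ with $|\alpha|_1\le A$.

Construction I uses (2) to shorten any list to $k$ members, but it turns an error $\xi$ into a polynomial multiple of $\sqrt\xi$. Applied feature by feature, it would quickly lose all accuracy. Construction II lengthens the lists and squares the error. Two applications of Construction II pay for one application of Construction I.

## 3. Construction I: shortening a list

In this section $P_1,\dots,P_k$ are arbitrary distributions on a product of $q$ finite alphabets, and we observe pairs from $\sum_iw_iP_i\otimes P_i$.

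We first need to turn a signed measure $g$ into a distribution that can be sampled. Define $[g]$ by the conditional probabilities

$$[g](y\mid x_1,\dots,x_{j-1})=\frac{g(x_1,\dots,x_{j-1},y)_+}{\sum_{y'}g(x_1,\dots,x_{j-1},y')_+}, \tag{3}$$

using the uniform law when the denominator vanishes.

**Lemma 1.** *Let $\xi\le1/2$. If $\|g\|\le1+3\xi$ and the total mass of $g$ is within $\xi$ of $1$, then $\|[g]-g\|\le12q\xi$.*

Given a list $\mathcal R$, put $\bar R=\sum_lR_l$ and

$$K(x)=\big(R_1(x),\dots,R_D(x)\big)^\top/\bar R(x),\qquad G=\sum_xK(x)K(x)^\top\bar R(x),$$

with $K(x)=0$ when $\bar R(x)=0$. Then $|K(x)|_1\le1$ and $R_\alpha=\bar R\,K^\top\alpha$. These facts and the Cauchy–Schwarz inequality give

$$|\psi(g)|_1\le\|g\|,\qquad \psi(R_\alpha)=G\alpha,\qquad \|R_\alpha\|^2\le D\,\alpha^\top G\alpha\le D\,|\alpha|_1|G\alpha|_\infty. \tag{4}$$

So $\psi$ nearly determines any distribution that $\mathcal R$ represents.

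Fix $A\ge1$, $\xi\in(0,1/2]$ and $\theta\in(0,1]$. The construction has five steps.

1. Draw $m$ pairs $(X_t,Y_t)$, and simulate $Z_1,\dots,Z_m$ from $\bar R/D$. Let $\hat M$ be the symmetric part of $m^{-1}\sum_tK(X_t)K(Y_t)^\top$, and set
$$\hat G=\frac Dm\sum_tK(Z_t)K(Z_t)^\top,\qquad \hat L(\alpha)=\frac Dm\sum_t|K(Z_t)^\top\alpha|.$$

2. Let the columns of $U$ be orthonormal eigenvectors for the $r=\min(k,D)$ largest eigenvalues of $\hat M$. Put $\Pi=I_D-UU^\top$.

3. Form the polytope
$$\mathcal C=\Big\{\alpha:\ |\alpha|_1\le A,\ \ \Big|\sum_l\alpha_l-1\Big|\le\xi,\ \ \hat L(\alpha)\le1+2\xi,\ \ |\Pi\hat G\alpha|_\infty\le3\xi\Big\}.$$

4. Start from the basis $v_s=\xi e_s$ of $\mathbb R^r$, where the $e_s$ are the standard unit vectors. Suppose some $\alpha\in\mathcal C$ has $U^\top\hat G\alpha=\sum_sb_sv_s$ with $|b_s|>2$ for an index $s$. Then replace $v_s$ by $U^\top\hat G\alpha$ and record $\alpha^s=\alpha$. Repeat until no such $\alpha$ exists.

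5. Return $Q_s=[R_{\alpha^s}]$ for each index $s$ that was ever replaced. If there is none, return the uniform distribution.

**Proposition 1.** *Let $\beta\in(0,1)$. For a suitable $m$, Construction I uses $\mathrm{poly}(D,A,1/\xi,1/\theta,\log(1/\beta))$ pairs, operations, and evaluations and draws of members of $\mathcal R$. It returns at most $k$ distributions. With probability at least $1-\beta$, every $P_i$ with $w_i\ge\theta$ that is $(A,\xi)$-represented by $\mathcal R$ is*

$$\big(2k,\ 32\,kq\sqrt{DA\xi}\,\big)\text{-represented}$$

*by the returned list.*

The new error does not depend on $\theta$. It also does not depend on whether the other components are represented. This is why no lower bound on the weights will be needed.

## 4. Construction II: squaring the error

Let $I=[a,b]$. Suppose a list $\mathcal L_J$ is given for every proper prefix and proper suffix $J$ of $I$. The empty interval carries the list consisting of the scalar $1$. Let $\mathcal L_I^+$ consist of the following distributions:

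- $Q\otimes1_y\otimes Q'$, for $j\in I$, $Q\in\mathcal L_{[a,j-1]}$, $Q'\in\mathcal L_{[j+1,b]}$ and $y$ a symbol of feature $j$;
- $Q\otimes Q'$, for $a\le j<b$, $Q\in\mathcal L_{[a,j]}$ and $Q'\in\mathcal L_{[j+1,b]}$.

If each given list has at most $L$ members, then $\mathcal L_I^+$ has at most $2dSL^2$.

**Proposition 2.** *Let $P$ be a product distribution and $A\ge1$. If each $\mathcal L_J$ $(A,\delta)$-represents $P^J$, then $\mathcal L_I^+$ $(2dA^2,\,2d\delta^2)$-represents $P^I$.*

The reason is that an inclusion–exclusion over the cut point cancels all first-order errors. Construction II uses no data.

## 5. The estimator: accuracy and running time

Fix $\delta>0$ and $\theta\in(0,1]$. We process the intervals $I$ in order of increasing length.

1. Form $\mathcal L_J^+$ for all nonempty $J\subsetneq I$.
2. Apply Construction II to these lists, obtaining a list $\mathcal L_I^{++}$.
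3. Apply Construction I to $\mathcal L_I^{++}$ with fresh pairs, $A=128d^3k^4$ and $\xi=8d^3\delta^4$. Call the result $\mathcal L_I$.

**Theorem 1.** *Let $\delta\le(3000\,d^6S^2k^5)^{-1}$. The recursion takes $\mathrm{poly}(d,k,S,1/\delta,1/\theta,\log(1/\beta))$ observations and time. With probability at least $1-\beta$, for every interval $I$ and every $i$ with $w_i\ge\theta$, the list $\mathcal L_I$ $(2k,\delta)$-represents $P_i^I$. Each list has at most $k$ members. These can be sampled, and their prefix marginals computed, in polynomial time.*

One more application of Construction I fits the mixture itself.

**Theorem 2.** *Let $\mu$ be any mixture of the form (1). There is an algorithm that uses*

$$\mathrm{poly}\big(N,k,S,1/\varepsilon,\log(1/\beta)\big)$$

*observations and time, and returns a probability distribution $\hat\mu$ with $d_{TV}(\hat\mu,\mu)\le\varepsilon$ with probability at least $1-\beta$. One can sample from $\hat\mu$ and evaluate its probabilities in polynomial time.*

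### 5.1 Unbounded features and some examples

**Corollary 1.** *Theorem 2 remains true if, for some known features $j$, the laws $P_{ij}$ are arbitrary log-concave densities on $\mathbb R$, or arbitrary log-concave mass functions on $\mathbb Z$. No bound on their locations or scales is needed.*

Many features that are observed once contain two draws. Suppose $F_\eta=H_\eta*H_\eta$, where $\{H_\eta\}$ is a natural exponential family. The sum of two draws from $H_\eta$ is sufficient for $\eta$. Given $x\sim F_\eta$, we can therefore simulate a first summand $u$ without knowing $\eta$, and $(u,x-u)$ has law $H_\eta\otimes H_\eta$.

**Example 1 (Poisson).** Take $u\sim\mathsf{Binomial}(x,1/2)$. The halves are Poisson, hence log-concave.

**Example 2 (Gamma with known shape $r$).** Take $u=xB$ with $B\sim\mathsf{Beta}(r/2,r/2)$. The logarithms of the halves are log-concave for every $r>0$.

**Example 3 (Negative Binomial with known shape $r\ge2$).** Take $u\sim\mathsf{Binomial}(x,B)$ with $B$ as above. The halves have shape $r/2\ge1$, hence are log-concave.

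**Example 4 (Normal with known variance $\sigma^2$).** Take $u\sim\mathsf{Normal}(x/2,\sigma^2/4)$.

**Example 5 (Binomial and multinomial with at least two trials).** Arrange the counted outcomes in uniformly random order, which gives (1) directly. Two trials give the model without admixture for diploid genotypes [22]. The case $d=1$ is the mixture of unigrams for documents.

**Corollary 2.** *Consider a mixture of $k$ product distributions, observed once per feature. Suppose each feature belongs to a known family from Examples 1–5, with arbitrary parameters in each component. With probability at least $1-\beta$, one can find a sampler within total variation $\varepsilon$ of the mixture. The time is polynomial in $d$, $k$, $1/\varepsilon$, $\log(1/\beta)$, and the numbers of trials and categories in Example 5.*

Indeed, we split the data, apply Corollary 1, and map each simulated vector back to its sums or counts. This map cannot increase total variation.

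### 5.2 Clustering at optimal separation

Let $n_j=2$ for all $j$, $k\ge2$, and $P_i=\bigotimes_jP_{ij}$. Suppose $w_i\ge w$ for all $i$. Measure the overlap of the components by

$$\rho=\max_{i\ne l}\int\sqrt{dP_i\,dP_l}.$$

**Theorem 3.** *In the setting of Theorem 2 or Corollary 1, let $\gamma\le1/2$.*

1. *If $\rho\le(\gamma w)^8$, then in time $\mathrm{poly}(d,S,1/w,1/\gamma)$ one can find, with probability at least $1-\gamma$, a polynomial-time rule that assigns a new observation to its component with error probability at most $\gamma$, up to relabelling.*
2. *If $\gamma\le w^2/4$ and some rule has error probability at most $\gamma$, even a rule that knows the mixture, then $\rho\le(\gamma w)^{1/12}$.*

For Poisson features with means $\lambda_{ij}$, the first condition reads

$$\min_{i\ne l}\sum_j\big(\sqrt{\lambda_{ij}}-\sqrt{\lambda_{lj}}\big)^2\ge32\log\frac1{\gamma w}.$$

## 6. A non-existence result for one draw

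With one Bernoulli draw per feature, $\int K\,dP$ is affine in each success probability. The square of that probability then has no kernel, so (2) is unavailable. This is a degree obstruction of the same kind as the Binomial example of [7].

The obstruction is also computational. We recall the standard argument [3, 6]. A statistical query of tolerance $\tau$ returns the mean of a chosen function with values in $[-1,1]$, up to error $\tau$.

**Proposition 3 (known).** *Let $k=2^{s-1}$. A statistical query algorithm that learns every mixture of $k$ Bernoulli products on $d$ features to total variation error less than $1/4$, with probability $2/3$, makes at least $\tau^2\{\frac23\binom ds-1\}$ queries.*

Our algorithm uses the data only through the matrices $\hat M$. In its last step $M=\psi(\mu)\psi(\mu)^\top$, which can be estimated from the mean of $K$. It can thus be run with polynomially many statistical queries of inverse polynomial tolerance. One draw and two draws are therefore separated within the same model of computation.

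## 7. Discussion

Two draws per feature suffice to learn any mixture of product distributions in fully polynomial time, and the classical count families supply the second draw by splitting.

The result has three limitations. The exponents of our polynomials are large, and we have not tried to make the algorithm practical. The estimate is a sequential sampler rather than a mixture with $k$ components. The splitting in Examples 2–4 needs the shape or variance to be known.

It would be interesting to know whether two trajectories similarly suffice for mixtures of Markov chains. There, rarely visited states obstruct our induction.

## Appendix A. Proofs related to Construction I

### A.1 Proof of Lemma 1

We first show that $\|[g]-P\|\le2q\|g-P\|$ for every distribution $P$. Replacing the conditional laws one coordinate at a time gives

$$\|[g]-P\|\le\sum_{j=1}^q\sum_{x_{<j}}P(x_{<j})\,\big\|[g](\cdot\mid x_{<j})-P(\cdot\mid x_{<j})\big\|.$$

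Put $u=g(x_{<j},\cdot)_+$ and $v=P(x_{<j},\cdot)$. If $u\ne0$, the summand is

$$\Big\|\frac{\|v\|}{\|u\|}u-v\Big\|\le\big|\|v\|-\|u\|\big|+\|u-v\|\le2\|u-v\|.$$

If $u=0$, it is at most $2\|v\|=2\|u-v\|$. Since $v\ge0$, we have $\|u-v\|\le\|g(x_{<j},\cdot)-v\|$. Taking marginals contracts the norm, so each $j$ contributes at most $2\|g-P\|$.

The hypotheses give $\|g_-\|\le2\xi$ and $1-\xi\le\|g_+\|\le1+2\xi$. Hence $P=g_+/\|g_+\|$ satisfies $\|g-P\|\le4\xi$. Therefore $\|[g]-g\|\le(2q+1)4\xi\le12q\xi$. ∎

### A.2 Proof of Proposition 1

**Part I: sampling errors.** For polynomial $m$, with probability at least $1-\beta$,

$$\|\hat M-M\|_{op}\le\frac{\theta\xi^2}2,\qquad\|\hat G-G\|_{op}\le\frac\xi A,\qquad\sup_{|\alpha|_1\le A}\big|\hat L(\alpha)-\|R_\alpha\|\big|\le\xi. \tag{5}$$

The first two bounds follow from Hoeffding's inequality applied to each entry. For the third, $\hat L(\alpha)$ averages variables in $[0,DA]$ with mean $\|R_\alpha\|$. Both functions of $\alpha$ are $D$-Lipschitz for $|\cdot|_1$. Apply Hoeffding's inequality on a $\xi/(4D)$-net of the ball, which has at most $(1+8DA/\xi)^D$ points.

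**Part II: running time.** Each $b_s$ in step 4 is linear in $\alpha$, so one round solves at most $2r$ linear programs. A replacement multiplies $|\det(v_1,\dots,v_r)|$ by $|b_s|>2$. The determinant starts at $\xi^r$. Every $v_s$ has length at most $DA$, so the determinant never exceeds $(DA)^r$. There are thus at most $r\log_2(DA/\xi)$ replacements.

For the rest of the proof assume (5). Fix $i$ with $w_i\ge\theta$, and $\alpha$ with $|\alpha|_1\le A$ and $\|P_i-R_\alpha\|\le\xi$.

**Part III: $\alpha$ belongs to $\mathcal C$.** Since $M$ has rank at most $k$, Weyl's inequality shows that all eigenvalues of $\hat M$ after the first $k$ are at most $\theta\xi^2/2$. For a unit vector $v$ orthogonal to the columns of $U$,

$$w_i\{v^\top\psi(P_i)\}^2\le v^\top Mv\le v^\top\hat Mv+\theta\xi^2/2\le\theta\xi^2.$$

Hence $|\Pi\psi(P_i)|_2\le\xi$. By (4) and (5), $|\hat G\alpha-\psi(P_i)|_2\le2\xi$. Therefore $|\Pi\hat G\alpha|_\infty\le3\xi$.

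Moreover, $R_\alpha$ has total mass $\sum_l\alpha_l$, which is within $\xi$ of $1$. Finally $\hat L(\alpha)\le\|R_\alpha\|+\xi\le1+2\xi$. So $\alpha\in\mathcal C$.

**Part IV: the new representation.** Let $T$ be the set of replaced indices. At termination, $U^\top\hat G\alpha=\sum_sb_sv_s$ with all $|b_s|\le2$. Put $z=\alpha-\sum_{s\in T}b_s\alpha^s$. Then $|z|_1\le3kA$, and

$$|UU^\top\hat Gz|_2=\Big|\sum_{s\notin T}b_s\xi e_s\Big|_2\le2k\xi,\qquad|\Pi\hat Gz|_\infty\le9k\xi,\qquad|(G-\hat G)z|_2\le3k\xi.$$

Thus $|Gz|_\infty\le14k\xi$, and (4) gives $\|R_z\|\le7k\sqrt{DA\xi}$.

Each $\alpha^s$ lies in $\mathcal C$, so $\|R_{\alpha^s}\|\le1+3\xi$ by (5). Lemma 1 gives $\|Q_s-R_{\alpha^s}\|\le12q\xi$. Altogether,

$$\Big\|P_i-\sum_{s\in T}b_sQ_s\Big\|\le\xi+7k\sqrt{DA\xi}+24kq\xi\le32kq\sqrt{DA\xi},$$

and $\sum_{s\in T}|b_s|\le2k$. ∎

## Appendix B. Proof related to Construction II

### B.1 Proof of Proposition 2

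Write $P_j$ for the $j$th factor of $P$. Let $f_j$ and $h_j$ be the combinations that represent $P^{[a,j]}$ and $P^{[j+1,b]}$, with $f_{a-1}=h_b=1$. Define

$$g=\sum_{j=a}^bf_{j-1}\otimes P_j\otimes h_j-\sum_{j=a}^{b-1}f_j\otimes h_j.$$

Since $P_j=\sum_yP_j(y)1_y$, the measure $g$ is a combination of members of $\mathcal L_I^+$. Its coefficients have $\ell_1$ norm at most $2dA^2$.

For $a\le j<b$ put $\Delta_j=f_{j-1}\otimes P_j-f_j$. Both terms are within $\delta$ of $P^{[a,j]}$, so $\|\Delta_j\|\le2\delta$. Regrouping the first identity below and telescoping the second, we obtain

$$g=\sum_{j=a}^{b-1}\Delta_j\otimes h_j+f_{b-1}\otimes P_b,\qquad P^I=\sum_{j=a}^{b-1}\Delta_j\otimes P^{[j+1,b]}+f_{b-1}\otimes P_b.$$

Hence

$$\|g-P^I\|\le\sum_{j=a}^{b-1}\|\Delta_j\|\,\|h_j-P^{[j+1,b]}\|\le2d\delta^2.\qquad∎$$

## Appendix C. Proofs related to the estimator

### C.1 Proof of Theorem 1

**Accuracy.** Give each use of Construction I failure probability $\beta/d^2$. Its pairs are independent of its input list, so all uses succeed with probability at least $1-\beta$.

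Fix $i$ with $w_i\ge\theta$ and argue by induction on the length of $I$. The empty interval is represented exactly. If the claim holds for all shorter intervals, Proposition 2 gives the following bounds.

| List | Members | Coefficient norm | Error |
|---|---|---|---|
| $\mathcal L_J$ | $k$ | $2k$ | $\delta$ |
| $\mathcal L_J^+$ | $2dSk^2$ | $8dk^2$ | $2d\delta^2$ |
| $\mathcal L_I^{++}$ | $8d^3S^3k^4$ | $128d^3k^4$ | $8d^3\delta^4$ |

By Proposition 1, $\mathcal L_I$ represents $P_i^I$ with coefficient norm $2k$ and error at most

$$32kd\sqrt{8192\,d^9S^3k^8\delta^4}\le3000\,d^6S^2k^5\delta^2\le\delta.$$

**Running time.** The lists are nested up to $d$ levels deep, so we must check that evaluation stays polynomial. Fix a point $x$. For a signed measure $g$ on $[a,b]$, call the numbers $g(x_a,\dots,x_{j-1},y)$, for all $j\in[a,b]$ and all symbols $y$, its *table* at $x$. A table has at most $dS$ entries.

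Three operations act on tables at the same $x$:

- The table of a product of distributions follows from the tables of its factors in $O(dS)$ operations.
- The table of a linear combination is the same combination of tables.
- The table of $[g]$ follows from that of $g$ by (3) in $O(dS)$ operations.

Compute the tables of all list members once, in order of increasing interval length. There are polynomially many members, so this takes polynomial time. The entries at position $j$ depend only on earlier coordinates of $x$, so $d$ such passes produce a draw. Proposition 1 then bounds the cost of the recursion. ∎

### C.2 Proof of Theorem 2

Split the $n_j$ draws of each feature into groups of two or three, and regard each group as a separate feature. We may thus assume $n_j\in\{2,3\}$ and $d\le N$. Order the features so that those with $n_j=3$ form an initial interval $J$, possibly empty. With $I=[1,d]$,

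$$\mu=\sum_iw_i\,P_i^I\otimes P_i^I\otimes P_i^J.$$

Apply Theorem 1 with failure probability $\beta/2$ and

$$\delta=\min\Big\{\frac1{3000\,d^6S^2k^5},\ \Big(\frac\varepsilon{256Nk^3}\Big)^2\Big\},\qquad\theta=\frac\delta k.$$

Let $\mathcal R$ consist of the at most $k^3$ products $Q\otimes Q'\otimes Q''$ with $Q,Q'\in\mathcal L_I$ and $Q''\in\mathcal L_J$. Each component with $w_i\ge\theta$ is represented by $\mathcal R$ with coefficient norm $8k^3$ and error $(1+\delta)^3-1\le7\delta$. The other components have total weight at most $\delta$. Hence $\mathcal R$ $(8k^3,8\delta)$-represents $\mu$.

Now regard $\mu$ as a mixture with one component, and use two independent observations as a pair. Proposition 1 does not require product components. Applied with threshold $1$ and failure probability $\beta/2$, it returns a single distribution $\hat\mu$ such that, for some scalar $b$,

$$\|\mu-b\hat\mu\|\le32N\sqrt{k^3\cdot8k^3\cdot8\delta}=256Nk^3\sqrt\delta\le\varepsilon.$$

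Comparing total masses gives $|b-1|\le\varepsilon$. So $\|\mu-\hat\mu\|\le2\varepsilon$. The tables of Section C.1 give evaluation, prefix marginals and sampling. ∎

### C.3 Proof of Corollary 1

**Lemma 2.** *Let $f$ be a log-concave density or mass function. Partition the line into intervals, each of which is a single integer or has mass at most $\tau\le1$. Let $\bar f$ give each cell the same mass as $f$, spread uniformly on bounded cells and in any fixed way on unbounded ones. Then $\|f-\bar f\|\le10\sqrt\tau$.*

*Proof.* Let $f$ attain its maximum $H$ at $x^*$. For $x\ge x^*$ and $t\ge0$, log-concavity gives $Hf(x+t)\le f(x)f(x^*+t)$. Summing or integrating over $t$ shows that $[x,\infty)$ has mass at most $f(x)/H$. The left tail is symmetric. So the complement of the bounded interval $B=\{f\ge H\sqrt\tau\}$ has mass at most $2\sqrt\tau$.

Single integers contribute no error. The other cells not contained in $B$ have total mass at most $2\sqrt\tau+2\tau$, so they contribute at most $8\sqrt\tau$.

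Each remaining cell has length or cardinality at most $\sqrt\tau/H$. Its contribution is at most this quantity times the oscillation of $f$ on the cell. Since $f$ is unimodal, the oscillations sum to at most $2H$. These cells contribute at most $2\sqrt\tau$. ∎

Put $\tau=(\varepsilon/20N)^2$ and $\theta=\varepsilon/(4k)$, and take $O((\tau\theta)^{-2}\log(2d/\beta))$ pilot observations. For each log-concave feature $j$, cut the line at the pilot values. In the discrete case each pilot value is its own cell.

By the Dvoretzky–Kiefer–Wolfowitz inequality, with probability at least $1-\beta/2$ every gap has mass at most $\tau\theta$ under $\sum_iw_iP_{ij}$. Lemma 2 then applies to $P_{ij}$ whenever $w_i\ge\theta$.

Replacing every draw by its cell gives a mixture of the form (1) on alphabets of polynomial size. Learn it to error $\varepsilon/2$ by Theorem 2, with failure probability $\beta/2$. Then spread the mass within cells as in Lemma 2, using laws with densities for continuous features. Binning and spreading move $\mu$ by at most $k\theta+5N\sqrt\tau=\varepsilon/2$ in total variation, and spreading does not increase the estimation error. ∎

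### C.4 Proof of Theorem 3

**First claim.** Put

$$t=\frac1{\gamma w}\ge4,\qquad m=\lceil w^{-1}\log(4t)\rceil\le t^2,\qquad\xi=\frac{\gamma^2}{32m^2}.$$

Learn $\hat\mu$ with $\|\hat\mu-\mu\|\le\xi$, with failure probability $\gamma/4$. Order the coordinates so that all first draws precede all second draws. The law $\hat p$ of the first draws is then a prefix marginal of $\hat\mu$.

Let $p=\sum_iw_iP_i$ and $\nu=\sum_{i\ne l}w_iw_lP_i\otimes P_l$. Pointwise, $\nu\le p\otimes p\le\nu+\mu$. Declare that $x$ and $x'$ have the same component when $(x,x')$ lies in

$$B=\{(x,x'):2\hat\mu(x,x')>\hat p(x)\hat p(x')\}.$$

The function $e=2|\hat\mu-\mu|+|\hat p\otimes\hat p-p\otimes p|$ has $\|e\|\le4\xi$. Off $B$ we have $2\mu\le\nu+\mu+e$, so $\mu\le\min(\mu,\nu)+e$. On $B$ we have $\nu\le2\mu+e$, so $\nu\le2\min(\mu,\nu)+e$. Also

$$\|\min(\mu,\nu)\|\le\int\sqrt{\mu\nu}\le\sum_h\sum_{i\ne l}\sqrt{w_hw_iw_l}\;\rho\le k^{3/2}\rho,$$

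because at least one of $i,l$ differs from $h$.

For the first draws of two independent observations, the test therefore errs with probability at most

$$\mu(B^c)+\nu(B)\le2k^{3/2}\rho+4\xi\le\frac{\gamma^2}{4m^2}=:\eta.$$

The last step uses $k\le1/w$, which gives $16k^{3/2}m^2\gamma^{-2}\le t^8\le1/\rho$.

Draw $m$ further observations as anchors. Each of the following events has probability at most $\gamma/4$:

- Some component has no anchor, since $ke^{-mw}\le\gamma/4$.
- Some test between anchors is wrong, since $m^2\eta\le\gamma/4$.
- Given the anchors and their components, a new observation is tested wrongly against some anchor with probability greater than $\gamma$. This follows from Markov's inequality and $m\eta/\gamma\le\gamma/4$.

Outside these events, the tests group the anchors correctly. Assigning a new observation to the group of an anchor that it matches has error probability at most $\gamma$.

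**Second claim.** Take $i\ne l$ attaining $\rho$. The laws $P_i\otimes P_i$ and $P_l\otimes P_l$ have Hellinger affinity $\rho^2$, so their minimum has mass at least $\rho^4/2$. Every rule thus errs with probability at least $w\rho^4/2$.

If $\gamma\le w^2/4$, then $\rho^4\le2\gamma/w\le\gamma^{1/2}$ and $\gamma w\ge\gamma^{3/2}$. Hence $\rho\le\gamma^{1/8}\le(\gamma w)^{1/12}$. ∎

### C.5 Proof of Proposition 3

For a set $T$ of $s$ features, let $\mu_T$ be uniform on the binary vectors with even parity on $T$. It is a mixture of $2^{s-1}$ products. Distinct $\mu_T$ are at total variation distance $1/2$.

The mean of a query $f$ under $\mu_T$ differs from its uniform mean by the Fourier coefficient $\hat f(T)$. By Parseval's identity, at most $\tau^{-2}$ sets have $|\hat f(T)|>\tau$.

Answer with the uniform mean whenever this is permitted, and fix the randomness of the algorithm. With $\ell$ queries, all but $\ell\tau^{-2}$ sets $T$ lead to the same output, which is accurate for at most one of them. Averaging over the randomness gives $\ell\tau^{-2}+1\ge\frac23\binom ds$. ∎
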